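\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fan}{F_{\rm an}}
\newcommand{\vs}{\varsigma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\title{The M\'ezard--Parisi formula fails for odd $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
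\maketitle

\begin{abstract}
The M\'ezard--Parisi formula expresses the free energy of a diluted spin glass as the infimum of an explicit functional. It was recently proved for the diluted $p$-spin model with even $p$. We show that it is false for every odd $p\ge3$ in the model with $\pm1$ couplings, that is, in random $p$-XORSAT. In the limit of large connectivity $\lambda$, the formula holds above the glass transition temperature and fails below it, where the infimum is smaller than the free energy by at least a constant times $\lambda^{-4(p-1)/p}$. We also show that, at any connectivity and temperature, no nontrivial symmetric one-step solution of the cavity equations minimizes the functional.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

M\'ezard and Parisi \cite{MP} extended the Parisi solution of the Sherrington--Kirkpatrick model to spin glasses on sparse random graphs. In the mathematical form given to it by Panchenko and Talagrand \cite{PT}, their solution is a variational formula: the limiting free energy is the infimum of an explicit functional over hierarchical trials. For the diluted $p$-spin model with even $p$, the interpolation of Franz and Leone \cite{FL,PT} shows that every trial gives an upper bound. The opposite inequality was recently established by Panchenko \cite{Pan} and, by another method, by OpenAI \cite{OAI}. The lower bound of \cite{Pan} holds for every $p$. For odd $p$, which includes the basic example of random $3$-XORSAT, the formula is therefore equivalent to the upper bound.

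There was good reason to regard the parity of $p$ as a technical matter. Guerra's bound \cite{Guerra} for the fully connected model was also first proved for even $p$. Talagrand's positivity principle \cite{Tpos} removed the restriction, and the Parisi formula holds for all $p$ \cite{PPF}. For random $K$-sat the interpolation works for all $K$ \cite{Tbook}. Franz and Leone expected on physical grounds that the remainder in their interpolation has the right sign for odd $p$ as well \cite[Section III]{FL}.

In this paper we prove that the restriction is essential. For every odd $p\ge3$ there are trials whose value is strictly below the free energy. At large connectivity this happens throughout the spin glass phase, including the range in which the fully connected model has full replica symmetry breaking, and it does not happen in the paramagnetic phase.

The reason is specific to diluted models. In the Parisi formula a trial enters only through its pair overlaps, which are nonnegative. A diluted trial also enters through its higher multioverlaps, and these can be negative. Starting from a trial that describes the Gibbs measure, we break its spin-flip symmetry by a small amount. The effect on the clause term of the functional is governed by a form of degree $p$. For even $p$ this form is definite. For odd $p$ it has nontrivial zeros, and along them the functional decreases. Most of the work is needed because the sites of a random hypergraph are not identical, so the form has to be nearly zero for a random choice of its $p$ arguments.

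Our results concern the infimum over all trials. They do not contradict the cavity method, which evaluates the functional at a solution of the cavity equations. They also leave open the bound for the symmetric one-step trials considered in \cite{FL}. We do not identify the free energy for odd $p$, and the proofs use that the couplings have constant modulus, so they do not cover Gaussian couplings.

\paragraph{Some related work.}
The symmetric one-step solution of the diluted $p$-spin model goes back to Franz, M\'ezard, Ricci-Tersenghi, Weigt and Zecchina \cite{FMRWZ} and to Franz, Leone, Ricci-Tersenghi and Zecchina \cite{FLRZ}. The comparison of diluted and Gaussian models at large connectivity is due to Guerra and Toninelli \cite{GT}. We use two theorems of Auffinger and Chen \cite{AC1,AC2} on Parisi measures. The phase diagram of the Gaussian pure $p$-spin model was determined by Zhou \cite{Zhou1,Zhou2}. For fully connected models with non-convex interactions, Chen and Mourrat \cite{CM} showed that the limiting free energy, when it exists, is a critical value of a Parisi-type functional. The diluted odd $p$-spin model is non-convex in a similar way, although its fully connected limit obeys the usual Parisi formula. Our main external input is the structure theory of \cite{Pan}.

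\section{Model and main results}\label{sec:model}

\subsection{The diluted $p$-spin model}
Throughout, $p\ge3$ is odd. For $\lambda,\beta>0$ and $\sigma\in\{-1,+1\}^N$, let
\[
 H_N(\sigma)=\beta\sum_{a=1}^{\pi(\lambda N)}J_a\,\sigma_{i_{1,a}}\cdots\sigma_{i_{p,a}},
 \qquad F_N=\frac1N\E\log\sum_\sigma e^{H_N(\sigma)}.
\]
The count $\pi(\lambda N)$ is Poisson with mean $\lambda N$, the indices are uniform, the $J_a$ are symmetric signs, and all these variables are independent. Put
\[
 t=\tanh\beta,\qquad \Fan=\log2+\lambda\log\cosh\beta .
\]
Jensen's inequality in the signs gives $F_N\le\Fan$.

\subsection{The M\'ezard--Parisi functional}
A \emph{trial} $m$ consists of a depth $r\ge1$, parameters $0<\zeta_0<\cdots<\zeta_{r-1}<1$ and a measurable function $h:[0,1]^{r+1}\to[-1,1]$. Attach independent uniform variables to the vertices of the infinitary tree of depth $r$, including its root. For a leaf $\alpha\in\mathbb N^r$, let $m^\alpha$ be the value of $h$ at the variables on the path to $\alpha$. Let $(V_\alpha)$ be an independent Ruelle probability cascade with the given parameters.

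A \emph{message} is an array $u^\alpha=tJm_1^\alpha\cdots m_{p-1}^\alpha$, where $J$ is a symmetric sign and the \emph{inputs} $m_j$ are independent copies of the array $m$. A \emph{cavity site} receives a Poisson number $D$, with mean $\lambda p$, of independent messages. Its factor and its output are
\begin{equation}\label{eq:cavity}
 \Lambda^\alpha(\vs)=\prod_{a\le D}(1+\vs u_a^\alpha),\qquad
 \xi^\alpha=\frac{\Av \vs\Lambda^\alpha(\vs)}{\Av\Lambda^\alpha(\vs)},
\end{equation}
where $\Av$ is the average over $\vs=\pm1$. The M\'ezard--Parisi functional is
\begin{gather}
 \cP(m)=\Fan+\Phi(m)-\lambda(p-1)\Psi(m),\label{eq:P}\\
 \Phi(m)=\E\log\sum_\alpha V_\alpha\Av\Lambda^\alpha(\vs),\qquad
 \Psi(m)=\E\log\sum_\alpha V_\alpha\bigl(1+tJm_1^\alpha\cdots m_p^\alpha\bigr).\notag
\end{gather}
We call $\Phi$ the site term and $\Psi$ the clause term. This is the functional of \cite{Pan}: the Poisson number of correction clauses used there contribute additively, by \eqref{eq:RPC} below. Allowing a variable at the root does not change the infimum \cite[Section 13]{Pan}. By \cite[Theorem 2.1]{Pan},
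\begin{equation}\label{eq:lower}
 \liminf_{N\to\infty}F_N\ge\inf_m\cP(m).
\end{equation}
The M\'ezard--Parisi formula is the statement that $F_N\to\inf_m\cP(m)$.

\subsection{Failure of the formula}
Consider the Gaussian Ising model with covariance $Nb^2R^p$, where $R$ is the overlap. Let $b_c\in(0,\infty)$ be its critical point, the supremum of those $b$ for which the limiting free energy equals $\log2+b^2/2$.

\begin{theorem}\label{thm:main}
Let $p\ge3$ be odd, fix $b>0$, and let $\lambda$ and $\beta$ be related by $\lambda\tanh^2\beta=b^2$.
\begin{enumerate}
\item[(a)] If $b<b_c$, then for all sufficiently large $\lambda$,
\[
 \lim_{N\to\infty}F_N=\inf_m\cP(m)=\Fan .
\]
\item[(b)] If $b>b_c$, there is $c=c(p,b)>0$ such that, for all sufficiently large $\lambda$,
\begin{equation}\label{eq:main}
 \liminf_{N\to\infty}F_N\ \ge\ \inf_m\cP(m)+c\,\lambda^{-4(p-1)/p}.
\end{equation}
\end{enumerate}
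\end{theorem}

In case (b), the upper bound $F_N\le\cP(m)+o(1)$ is false for some trial. Every trial defines a spin distribution. Hence the Aizenman--Sims--Starr principle \cite{ASS}, which for even $p$ gives the free energy as an infimum over all spin distributions \cite{Spins}, also fails for odd $p$.

The second result shows that the mechanism is present at every connectivity. For a trial with $r=1$, the conditional law $P$ of $m^\alpha$ given the root variable is called its \emph{survey}. Given $D$, the signs $J_a$ and independent surveys at all inputs, form the law of $\xi$ under the product of these surveys reweighted by $(\Av\Lambda)^{\zeta_0}$. The trial is a \emph{one-step solution} of the cavity equations if this random measure has the same distribution as $P$. It is \emph{symmetric} if $P$ is almost surely invariant under $x\mapsto-x$, and \emph{nontrivial} if $P\ne\delta_0$ with positive probability.

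\begin{theorem}\label{thm:onestep}
Let $p\ge3$ be odd and let $\lambda,\beta>0$ be arbitrary. For every nontrivial symmetric one-step solution $m$, there is a trial $\widetilde m$ with $r=1$ and the same parameter $\zeta_0$ such that $\cP(\widetilde m)<\cP(m)$.
\end{theorem}

Thus the one-step prediction for the glass phase and the M\'ezard--Parisi formula cannot both be correct at any value of $(\lambda,\beta)$.

\section{Cascades and cavity fields}\label{sec:tools}

\subsection{The cascade recursion}
We allow the variable at a vertex to take values in a standard Borel space and to be generated by a kernel from the variables of its ancestors, independently for different children. Any such array can be rewritten in terms of uniform variables. Let $\cF_j$ be generated by the variables on one path through depth $j$. For a function $Y$ of the variables on this path, set $Y_r=Y$ and
\begin{equation}\label{eq:rec}
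 Y_j=\frac1{\zeta_j}\log\E\bigl[e^{\zeta_jY_{j+1}}\mid\cF_j\bigr],\qquad
 \rho_j=e^{\zeta_j(Y_{j+1}-Y_j)}.
\end{equation}
Multiplying the kernel from depth $j$ to depth $j+1$ by $\rho_j$, for every $j$, defines the \emph{tilted} law. We use two standard facts \cite{BS}, \cite[Theorems 2.9 and 4.4]{SKbook}. First,
\begin{equation}\label{eq:RPC}
 \E\log\sum_\alpha V_\alpha e^{Y^\alpha}=\E Y_0 .
\end{equation}
Second, we have the \emph{invariance property}. After a relabeling of the tree, the normalized weights proportional to $V_\alpha e^{Y^\alpha}$ form a cascade with the same parameters, and they are independent of the vertex variables, which follow the tilted law. If $Y$ is a sum of functions of independent arrays, then the recursion is additive and the tilt factorizes.

Summation by parts shows, as in \cite[Section 8.2]{Pan}, that for $i<j$ and every real $y$,
\begin{equation}\label{eq:abel}
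 |\log(\rho_i\cdots\rho_{j-1})|\le2\max_{i\le l\le j}|Y_l-y| .
\end{equation}

\begin{lemma}\label{lem:jensen}
Start the recursion at a depth $k<r$, from two $\cF_k$-measurable functions $Y$ and $Y+Y'$. Let $\tE$ be the expectation tilted by $Y$, conditionally on the root. Then
\[
 \tE Y'\le(Y+Y')_0-Y_0\le\frac1{\zeta_k}\log\tE e^{\zeta_kY'} .
\]
\end{lemma}
\begin{proof}
The differences $\Delta_j=(Y+Y')_j-Y_j$ satisfy $\Delta_j=\zeta_j^{-1}\log\tE[e^{\zeta_j\Delta_{j+1}}\mid\cF_j]$. Apply Jensen's inequality at each step, using $0<\zeta_j<\zeta_k$.
\end{proof}

\subsection{Multioverlaps}
The \emph{shape} $T$ of leaves $\alpha_1,\ldots,\alpha_n$ is the matrix of the depths of their last common ancestors. Let $\mu_n$ be the law of the shape of $n$ replicas sampled from the cascade, and let $\|\cdot\|$ be the norm of $L^2(\mu_n)$. The \emph{multioverlaps} of a trial are
\[
 Q_n(T)=\E\, m^{\alpha_1}\cdots m^{\alpha_n}.
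\]
For a pair with last common ancestor at depth $j$, we have $Q_2=q_j:=\E(\E[m\mid\cF_j])^2$. The \emph{overlap distribution} of the trial is
\[
 \mu=\sum_{j=0}^r(\zeta_j-\zeta_{j-1})\delta_{q_j},\qquad \zeta_{-1}=0,\quad\zeta_r=1 .
\]
Every finitely supported probability measure on $[0,1]$ arises in this way. To see this, put a uniform variable $U$ at the root and a symmetric sign at every vertex. Let $m^\alpha$ be the sign at the first depth $j$ with $U\le q_j$, and zero if there is no such depth.

In a shape $T$, choose a pair of replicas with the deepest common ancestor, at depth $j$. Integrating these two replicas beyond depth $j$ and bounding the other factors by one gives $|Q_n(T)|\le q_j$. Consequently, for $n\ge2$ and $l\ge1$,
\begin{equation}\label{eq:Qbound}
 \int|Q_n|^l\,d\mu_n\le n^2\int q^l\,d\mu .
\end{equation}
Expanding the logarithm in the clause term gives
\begin{equation}\label{eq:Psi}
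 \Psi(m)=-\sum_{n\text{ even}}\frac{t^n}n\int Q_n^p\,d\mu_n .
\end{equation}
Sums over even integers always start at $2$.

\subsection{Comparison of cavity fields}
From now on, except in Section \ref{sec:onestep}, we take $\lambda t^2=b^2$ with $t$ sufficiently small. The positive constants $c,C$ depend only on $p$ and $b$. In particular, they do not depend on the trial or on its depth.

We consider two kinds of \emph{cavity fields} on a fixed cascade, and assign to each its moments $M_n$, for even $n$. The first is the factor $\Lambda$ in \eqref{eq:cavity}, with $M_n=\lambda pt^nQ_n^{p-1}$. The second is
\begin{equation}\label{eq:gauss}
 \Gamma^\alpha(\vs)=\exp\bigl(\vs y^\alpha-\tfrac12\E(y^\alpha)^2\bigr),
\end{equation}
where $y$ is centered Gaussian with covariance $M_2=pb^2Q_2^{p-1}$, and $M_n=0$ for $n\ge4$. Multiplying the Poisson mean or the covariance by $s$ multiplies the moments by $s$. We also allow products of independent fields, whose moments add.

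For a field $\Lambda$, define $\Phi(\Lambda)$ as in \eqref{eq:P}, and let $\langle\cdot\rangle$ be the average over replicas $(\alpha,\vs)$ with weights proportional to $V_\alpha\Lambda^\alpha(\vs)$. By invariance, shapes have law $\mu_n$ under $\E\langle\cdot\rangle$. Put
\[
 R_n(T)=\frac{\E\langle\vs_1\cdots\vs_n\one_T\rangle}{\mu_n(T)} .
\]

\begin{lemma}\label{lem:interp}
Let $\Lambda,\Lambda'$ be two fields on the same cascade, and let $R^s_n$ correspond to the interpolating field with moments $sM+(1-s)M'$. Then
\begin{align}
 \Phi(\Lambda)-\Phi(\Lambda')&=-\int_0^1\sum_{n\text{ even}}\frac1n\int R_n^s\,(M_n-M_n')\,d\mu_n\,ds,\label{eq:dPhi}\\
 \|R_n-R_n'\|&\le2^n\sum_{l\text{ even}}3^l\|M_l-M_l'\|.\label{eq:dR}
\end{align}
\end{lemma}
\begin{proof}
The derivative in a Poisson mean is the expected effect of adding one message $u$. For $\Phi$ this effect is $\E\log(1+\langle\vs u\rangle)$. Expand the logarithm and average over $u$. The sign $J$ removes the odd terms, and we obtain \eqref{eq:dPhi}.

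Next let $f$ be a function of the shape of $n$ replicas, with $\|f\|=1$. Adding $u$ replaces $\langle f\vs_1\cdots\vs_n\rangle$ by
\[
 \Bigl\langle f\vs_1\cdots\vs_n\prod_{i\le n}(1+\vs_iu^{\alpha_i})\Bigr\rangle\,(1+\langle\vs u\rangle)^{-n}.
\]
Expand in powers of $u$. Each term of degree $l$ involves $u$ at $l$ distinct replica indices. The absolute coefficients of these terms add up to the coefficient of $z^l$ in $((1+z)/(1-z))^n$, which is at most $2^n3^l$, as one sees by taking $z=1/3$. In the derivative along the interpolation, each term carries the factor $M_l-M_l'$, and by the Cauchy--Schwarz inequality it is at most $\|M_l-M_l'\|$. This proves \eqref{eq:dR}. For a Gaussian field, integration by parts produces exactly the terms of degree two in both computations.
\end{proof}

For a trial $m$, let $\cT m$ be the trial on the same cascade whose value is the output $\xi$ of a cavity site and whose vertex variables follow the law tilted by $Y=\log\Av\Lambda$. By invariance, its multioverlaps are the $R_n$. For trials on the same cascade, put
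\[
 d(m,m')=\sup_{n\text{ even}}2^{-n}\|Q_n-Q_n'\| .
\]
Equations \eqref{eq:Psi} and \eqref{eq:dPhi} imply
\begin{equation}\label{eq:lip}
 |\cP(m)-\cP(m')|\le C\,d(m,m').
\end{equation}

\subsection{The Gaussian limit}\label{sec:gauss}
With $\Gamma$ as in \eqref{eq:gauss}, let
\[
 \cG_b(\mu)=\Phi(\Gamma)+\frac{p-1}2\,b^2\int q^p\,d\mu .
\]
This is the Parisi functional of the Gaussian model minus its annealed value $\log2+b^2/2$. We have $\cG_b(\delta_0)=0$, and by the Parisi formula \cite{PPF}, $b_c=\sup\{b:\inf\cG_b=0\}$. The functional $\cG_b$ extends to a weakly continuous function of probability measures on $[0,1]$ \cite{Guerra}. It has a unique minimizer $\mu^*$ \cite{AC2}, and $0$ belongs to the support of $\mu^*$ \cite[Theorem 1]{AC1}. If $b>b_c$, then $\mu^*\ne\delta_0$.

\begin{lemma}\label{lem:gauss}
For every trial, $|\cP(m)-\Fan-\cG_b(\mu)|\le Ct^2\int q^p\,d\mu$.
\end{lemma}
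\begin{proof}
Apply Lemma \ref{lem:interp} to $\Lambda$ and $\Gamma$, which have the same $M_2$. Let $I=\int q^{2p-2}d\mu$. By \eqref{eq:Qbound}, $\|M_n\|\le\lambda p\,nt^n\sqrt I$. Comparing the interpolating field with the trivial field by \eqref{eq:dR} gives $\|R_n^s\|\le C2^n\sqrt I$. Hence
\[
 |\Phi(\Lambda)-\Phi(\Gamma)|\le C\lambda\sum_{n\ge4}(2t)^nI\le Ct^2\int q^p\,d\mu .
\]
The term $n=2$ of \eqref{eq:Psi} gives the second term of $\cG_b$. The terms $n\ge4$ are bounded by \eqref{eq:Qbound}.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

\paragraph{Cost and gain.}
Consider a symmetric one-step trial with parameter $\zeta$. Give every site an independent sign $s$ and replace its survey $P$ by $P+s\kappa$, where $\kappa$ is an odd signed measure with moments $a_n$. Both $\Phi$ and $\Psi$ are expected logarithms of quantities whose average over the signs is unchanged, so both decrease. In \eqref{eq:P}, the decrease of $\Phi$ is a gain and the decrease of $\Psi$ is a cost. If all sites had the same survey, the cost would be governed by the square of
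\begin{equation}\label{eq:form}
 \sum_{n\text{ odd}}\binom\zeta nt^na_n^p .
\end{equation}
The coefficients are positive. Since $p$ is odd, we can still make the sum vanish, by taking $a_1$ and $a_3$ of opposite signs. The resulting trial has a negative multioverlap of order four. The gain depends on the even powers $a_n^{p-1}$, and there is no cancellation in it.

\paragraph{Sites are not identical.}
The $p$ inputs of a clause have different surveys, so $a_n^p$ is in fact a product of $p$ independent random moments. In Section \ref{sec:onestep} we perturb only sites with very small magnetizations, where finitely many moments decide the outcome and can be prescribed. This proves Theorem \ref{thm:onestep}. With an unbounded number of levels the argument is not available, because there are unboundedly many shapes of three replicas. For Theorem \ref{thm:main} we use instead that at large connectivity the sites differ from each other only by $O(t)$.

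\paragraph{The general argument.}
Section \ref{sec:reduction} produces a trial whose value is at most the free energy, up to a negligible error, and which has an exact spin-flip symmetry at one level. Section \ref{sec:site} contains estimates for a cavity site at that level. In Section \ref{sec:null} we choose a perturbation with $a_1$ of order $-t^{2/p}$ for which the analogue of \eqref{eq:form} is $O(t^5)$. In Section \ref{sec:end} we show that the cost is $O(\lambda t^{10})=O(t^8)$, while the gain is at least of order $a_1^{4(p-1)}\asymp t^{8-8/p}$.

\section{One-step solutions}\label{sec:onestep}

\begin{proof}[Proof of Theorem \ref{thm:onestep}]
Write $\zeta=\zeta_0$. In this proof, constants may depend on $p,\lambda,\beta$ and the given solution. They do not depend on the integers $K\ge2$ and $L\ge1$ introduced below, unless they carry the subscript $K$. By \eqref{eq:RPC},
\[
 \Psi=\frac1\zeta\E\log\int(1+tJx_1\cdots x_p)^\zeta\prod_jP_j(dx_j),\qquad
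 \Phi=\frac1\zeta\E\log\int(\Av\Lambda)^\zeta\prod_{a,j}P_{a,j}(dx_{a,j}).
\]

\emph{1. Surveys with many points in their support.}
With positive probability, a cavity site receives $2K$ messages, all with nontrivial inputs. Then $\tanh^{-1}\xi=\sum_a\tanh^{-1}u_a$ has at least $2K+1$ points in its support, and reweighting does not change the support. Thus, with positive probability, $P$ has at least $K$ support points in $(0,1]$, and $x,x^3,\ldots,x^{2K-1}$ are linearly independent in $L^2(P)$. It follows that there are $B_K<\infty$ and an event of probability $\theta_K>0$ on which some odd polynomials $g_1,g_3$ satisfy
\begin{equation}\label{eq:dual}
 \sup_{[-1,1]}|g_i|\le B_K,\qquad \int x^ng_i(x)\,P(dx)=\one\{n=i\}\quad\text{for odd }n<2K .
\end{equation}

\emph{2. Small surveys.}
Fix $\varepsilon>0$ such that $P(|x|\ge\varepsilon)\ge\varepsilon$ with positive probability. A site with $D=1$ has $\Av\Lambda=1$, so its survey is the law of $tJx_1\cdots x_{p-1}$, with no reweighting. Iterate the cavity equation $L$ times along the first input. Require that $D=1$ at each step, that all the other inputs have the property just stated, and that the last survey $P'$ satisfies \eqref{eq:dual}. This event has probability at least $\theta_Ke^{-CL}$. On it, $P$ is the law of $yx$, where $x\sim P'$, the variable $y$ is independent of $x$, $|y|\le t^L$, and the event $\{|y|\ge e^{-CL}\}$ has probability $w\ge e^{-CL}$.

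Define $\gamma\in(0,1)$ by $\zeta\gamma^p=\binom\zeta3t^2$, and let $a=e^{-4CL}/(4B_K)$. The function
\[
 G(y,x)=\frac{\one\{|y|\ge e^{-CL}\}}{w}\Bigl(-\frac{\gamma a\,g_1(x)}y+\frac{a\,g_3(x)}{y^3}\Bigr)
\]
is odd in $x$ and bounded by $1/2$. Let $\kappa$ be the image under $(y,x)\mapsto yx$ of the signed measure with density $G$. It is odd, $|\kappa|\le P/2$, and its odd moments are
\begin{equation}\label{eq:moments}
 a_1=-\gamma a,\qquad a_3=a,\qquad a_n=0\quad(3<n<2K),\qquad |a_n|\le t^{2KL}\quad(n>2K).
\end{equation}
Off the event above, put $\kappa=0$. Let $\widetilde m$ have survey $P+s\kappa$, where $s$ is an independent symmetric sign.

\emph{3. Cost and gain.}
The integral in $\Psi$ is at least $1-t$. It changes only if all $p$ inputs are perturbed, and then by
\[
 Js_1\cdots s_p\sum_{n\text{ odd}}\binom\zeta nt^n\prod_{j\le p}a_n^{(j)} .
\]
The terms $n=1$ and $n=3$ cancel by the choice of $\gamma$. Hence $\Psi$ changes by $O(t^{2KL})$.

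The integral in $\Phi$ is affine in each sign $s$. By Jensen's inequality, the average of its logarithm over the signs does not increase. Now suppose that $D=2$ and that all $2p-2$ inputs are perturbed, an event of probability at least $c_Ke^{-CL}$. Then $\Av\Lambda=1+u_1u_2$, and the integral changes from its value $Z\le2$ to $Z\pm E$, with a symmetric sign, where
\[
 E=\sum_{n\text{ odd}}\binom\zeta nt^{2n}\prod_{j\le2p-2}a_n^{(j)}\ge\zeta t^2(\gamma a)^{2p-2}-O(t^{2KL}).
\]
The averaged logarithm therefore decreases by at least $E^2/8$. Altogether, there is a constant $C'$ such that, for $K$ with $t^{2K}<e^{-C'}$ and $L$ sufficiently large,
\[
 \cP(\widetilde m)-\cP(m)\le-c_Ke^{-C'L}+O(t^{2KL})<0 .\qedhere
\]
\end{proof}

\section{Reduction to a symmetric level}\label{sec:reduction}

\subsection{Approximate solutions of the cavity equations}
We need slightly more than \eqref{eq:lower}: the trials that give the lower bound can be chosen to nearly solve the cavity equations.

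\begin{proposition}\label{prop:approx}
For every $\delta>0$ there is a trial $m$ with
\[
 \cP(m)\le\liminf_{N\to\infty}F_N+\delta,\qquad d(m,\cT m)\le\delta .
\]
\end{proposition}
\begin{proof}
Here $\lambda$ and $\beta$ are fixed. We use the following results of \cite{Pan}, valid for every $p$. For $\epsilon>0$, a perturbation is added to $H_N$ which changes $F_N$ and the functional by $O(\sqrt\epsilon)$. It changes the logarithm of a cavity factor by at most a random variable of mean $O(\sqrt\epsilon)$, uniformly in the magnetizations \cite[Sections 3.1 and 13]{Pan}. The perturbed model has an asymptotic Gibbs measure $G$, a random probability measure on functions $m:[0,1]\to[-1,1]$, which satisfies the cavity equations and at which the perturbed functional is at most the lower limit of the perturbed free energy \cite[Theorem 3.1]{Pan}. The finite-dimensional spin distributions of $G$ are limits of those of mixtures of trials \cite[Theorem 4.2 and Proposition 4.3]{Pan}.

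In this proof, let $\langle\cdot\rangle$ denote the average over $G$. Take two independent unperturbed cavity sites, with inputs of the form $m(v)$ for independent uniform $v$. Write $\Lambda_1,\Lambda_2$ for their factors averaged over $\vs$, and $\xi_1,\xi_2$ for their outputs. With further independent uniform variables $v_1,v_2$, put
\[
 I_n^0=\E\langle m(v_1)m(v_2)\rangle^n,\quad
 I_n^1=\E\Bigl(\frac{\langle\Lambda_1\xi_1m(v_2)\rangle}{\langle\Lambda_1\rangle}\Bigr)^n,\quad
 I_n^2=\E\Bigl(\frac{\langle\Lambda_1\Lambda_2\xi_1\xi_2\rangle}{\langle\Lambda_1\Lambda_2\rangle}\Bigr)^n .
\]
The cavity equations with one and with two cavity sites say that the perturbed versions of these three quantities are equal. Therefore $I_n^0-2I_n^1+I_n^2=O(n\sqrt\epsilon)$.

The functional and the $I_n^j$ are affine and continuous functions of the spin distribution. Indeed, after truncating the Poisson counts, the denominators and the arguments of the logarithms stay in a compact subset of $(0,\infty)$. Polynomial approximation then reduces each quantity to finitely many spin moments, because $\Lambda_i$ and $\Lambda_i\xi_i$ are affine in every input. For a trial, invariance and the factorization of the tilt give
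\[
 I_n^0=\int Q_n^2\,d\mu_n,\qquad I_n^1=\int Q_nR_n\,d\mu_n,\qquad I_n^2=\int R_n^2\,d\mu_n .
\]
Letting $\epsilon\to0$, we obtain a sequence of mixtures of trials over which the average of $\cP$ is at most $\liminf F_N+o(1)$, and the average of $\sum_n4^{-n}\|Q_n-R_n\|^2$ is $o(1)$. By Markov's inequality, the components with $d(m,\cT m)>\delta$ have total weight $o(1)$. Since $\cP$ is bounded, one of the other components has the required value.
\end{proof}

\subsection{An exact symmetry}
Fix $k<r$. Write $\omega$ for the variables on a path through depth $k$, and $X$ for the variable at depth $k+1$. Call a trial \emph{symmetric at depth $k+1$} if there is an involution of $X$ that preserves its conditional law given $\omega$, leaves the deeper kernels unchanged, and reverses the sign of $m$. The words odd and even, for functions of $X$, refer to this involution.

Call a shape \emph{odd} if some vertex of depth $k+1$ lies on an odd number of its paths. The multioverlaps of a symmetric trial vanish on odd shapes. If $m$ is symmetric, then so is $\cT m$. Indeed, applying the involution to the first input of every message reverses all the messages, so it preserves $\Av\Lambda$ and reverses $\xi$.

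\begin{proposition}\label{prop:sym}
Let $b>b_c$, and suppose that $\liminf F_N\le\inf\cP+t^2$. Then there is a trial $\bar m$, symmetric at some depth $k+1$, such that
\begin{equation}\label{eq:sym}
 c\le\zeta_k\le1-c,\qquad q_{k+1}\ge c,\qquad \cP(\cT\bar m)\le\liminf_{N\to\infty}F_N+Ct^8 .
\end{equation}
\end{proposition}
\begin{proof}
Take $m$ from Proposition \ref{prop:approx} with $\delta=t^8$. By Lemma \ref{lem:gauss} and the assumption, its overlap distribution satisfies $\cG_b(\mu)\le\inf\cG_b+Ct^2$. Hence $\mu$ is weakly close to $\mu^*$ when $t$ is small. Fix $0<\varepsilon\le1/(144pb^2)$ with $\mu^*((\varepsilon,1])>0$. Since $0$ is in the support of $\mu^*$, both $\mu([0,\varepsilon])$ and $\mu((\varepsilon,1])$ are at least $c$. Let $k$ be the largest index with $q_k\le\varepsilon$. Then $k<r$, $\zeta_k=\mu([0,\varepsilon])$ and $q_{k+1}>\varepsilon$.

Obtain $\bar m$ by multiplying $m$ by an independent symmetric sign attached to each vertex of depth $k+1$. This trial is symmetric and has the same $q_{k+1}$. Its multioverlaps vanish on odd shapes and equal $Q_n$ on the others. Let $E=d(m,\bar m)$. On odd shapes of two replicas we have $Q_2\le\varepsilon$. Therefore the moments of the two cavity fields satisfy
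\[
 \|M_2-\bar M_2\|\le4pb^2\varepsilon E,\qquad \|M_l-\bar M_l\|\le\lambda p(2t)^lE .
\]
By \eqref{eq:dR},
\[
 d(\cT m,\cT\bar m)\le\Bigl(36pb^2\varepsilon+\lambda p\sum_{l\ge4}(6t)^l\Bigr)E\le\frac E2 .
\]
The multioverlaps of $\cT\bar m$ also vanish on odd shapes, so
\[
 E\le d(m,\cT\bar m)\le\delta+E/2 .
\]
Thus $d(m,\cT\bar m)\le2\delta$, and \eqref{eq:lip} completes the proof.
\end{proof}

\section{Estimates at one cavity site}\label{sec:site}

Consider a cavity site built from a trial that is symmetric at depth $k+1$, and write $\zeta=\zeta_k\ge c$. In this section, $\omega$ collects $D$, the signs $J_a$ and the variables of all inputs through depth $k$, and $X$ collects their variables at depth $k+1$. Let $\E_X$ be the untilted average over $X$ given $\omega$. Apply \eqref{eq:rec} to $Y=\log\Av\Lambda$ and set
\[
 W=e^{\zeta Y_{k+1}},\qquad Z=\E_XW,\qquad x_j=\sum_{a\le D}\E[u_a\mid\cF_j],\qquad x=x_{k+1}.
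\]
The tilted law of $X$ given $\omega$ has density $W/Z$, and $x$ is odd.

For a shape $T$ of leaves that descend from one vertex of depth $k+1$, let $f_T(\omega,X)$ be the tilted expectation of the product of their outputs, given $(\omega,X)$. We write $f_1$ in the case of one leaf. The parity of $f_T$ is that of the number of leaves.

\subsection{Bounds on the tilt}
\begin{lemma}\label{lem:tilt}
Suppose that $D\le2\lambda p$.
\begin{enumerate}
\item[(a)] We have $W\ge c$ and $\E_XW^2\le C$. Given the root, the tilted law of $\omega$ has a density between $c$ and $C$.
\item[(b)] There is a constant $x_*$ such that, for $x\ge x_*$ and every shape $T$ of three leaves,
\[
 f_1\ge1/2,\qquad ce^{-2x}\le f_1-f_T\le Ce^{-2x}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $Dt^2\le C$. Jensen's inequality gives $\E[Y\mid\cF_j]\le Y_j\le\log\E[e^Y\mid\cF_j]$. The messages are conditionally independent, and $v-v^2\le\log(1+v)\le v$ for $|v|\le1/2$. Therefore
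\begin{equation}\label{eq:Yx}
 |x_j|-C\le Y_j\le|x_j| .
\end{equation}
Given $\omega$, the variable $x$ is a sum of $D$ independent symmetric variables bounded by $t$. Hoeffding's lemma and \eqref{eq:Yx} give the bounds on $W$. Hence $|Y_j|\le C$ for $j\le k$, and \eqref{eq:abel} completes the proof of (a).

For (b), condition on $(\omega,X)$ and let $\tE$ be the tilted expectation. Write $\xi=\tanh H$, where $H=\sum_a\tanh^{-1}u_a=x_r+O(1)$. By \eqref{eq:abel} and \eqref{eq:Yx}, the density of the tilt is at most $C\exp(2\max_{j>k}|x_j-x|)$. Under the untilted law, $(x_j-x)_{j>k}$ is a martingale whose last term is a sum of $D$ independent centered variables bounded by $2t$. The inequalities of Doob and Hoeffding give $\tE e^{4|H-x|}\le C$. Since $1-\xi=2/(1+e^{2H})$, it follows that for $x\ge0$,
\begin{equation}\label{eq:tail}
 ce^{-2x}\le\tE(1-\xi)\le Ce^{-2x},\qquad \tE(1-\xi)^2\le Ce^{-4x}.
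\end{equation}
Let $\xi_j=\tE[\xi\mid\cF_j]$. In the shape $T$, two of the leaves have their last common ancestor at some depth $j$, and the third separates from them at a depth $i\le j$. Thus $f_T=\tE\,\xi_i\xi_j^2$ and
\[
 f_1-f_T=\tE\,\xi_i(1-\xi_j^2)=\tE(1-\xi_j^2)-\tE(1-\xi_i)(1-\xi_j^2).
\]
This is at most $2\tE(1-\xi)$. By the Jensen and Cauchy--Schwarz inequalities, it is at least
\[
 \tE(1-\xi^2)-2\tE(1-\xi)^2=2\tE(1-\xi)-3\tE(1-\xi)^2 .
\]
Now (b) follows from \eqref{eq:tail}.
\end{proof}

\subsection{Adding one or two messages}
Fix $(\omega,X)$, with any value of $D$. In the next lemma, $\langle\cdot\rangle$ is the Gibbs average over $(\alpha,\vs)$ on the subtree that descends from a vertex of depth $k+1$, and $\E$ averages all the randomness of this subtree. Let $v_1,v_2$ be arrays on the subtree that are generated by kernels as above, bounded by one, and independent of each other and of the site. Let $\bar v_i=\E v_i^\alpha$. Denote by $W(z_1,z_2)$ and $f_T(z_1,z_2)$ the quantities obtained after adding the messages $z_1v_1$ and $z_2v_2$.

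\begin{lemma}\label{lem:add}
For $|z_1|,|z_2|\le1/8$ and shapes of at most three leaves, these functions are analytic, $|W(z_1,z_2)|\le2W$ and $|f_T(z_1,z_2)|\le C$. Moreover,
\begin{equation}\label{eq:derivs}
 \partial_1W(0,z_2)=\zeta\,\bar v_1\,W(0,z_2)f_1(0,z_2),\qquad
 \partial_1\partial_2W(0,0)=\zeta\chi\,\bar v_1\bar v_2\,W,
\end{equation}
where $\chi\ge\zeta$ does not depend on $v_1,v_2$.
\end{lemma}
\begin{proof}
Put $K=(1+z_1\vs v_1)(1+z_2\vs v_2)$, so that $|K-1|\le17/64$. By \eqref{eq:RPC} and invariance,
\[
 W(z_1,z_2)=W\exp(\zeta\,\E\log\langle K\rangle),\qquad
 f_T(z_1,z_2)=\frac1{\E\langle\one_T\rangle}\,\E\frac{\langle\one_T\prod_{i\le n}\vs_iK_i\rangle}{\langle K\rangle^n},
\]
where $K_i$ is evaluated at the $i$th replica. These formulas give analyticity and the bounds. Differentiating and using independence gives \eqref{eq:derivs} with $\chi=1-\E\langle\vs\rangle^2+\zeta f_1^2$. Two replicas separate at the root of the subtree with probability $\zeta_{k+1}$, and given this event the mean of $\vs_1\vs_2$ is $f_1^2$. Hence $\E\langle\vs\rangle^2\le\zeta_{k+1}f_1^2+1-\zeta_{k+1}$. If $k+1=r$, the same bound holds with $\zeta_r=1$. Therefore $\chi\ge\zeta_{k+1}(1-f_1^2)+\zeta f_1^2\ge\zeta$.
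\end{proof}

\begin{lemma}\label{lem:conc}
Let $\phi$ be smooth and compactly supported, and let $T$ have one or three leaves. Under the untilted law of $\omega$,
\[
 \Var\Bigl(\frac{\E_X[Wf_T\,\phi(x)]}Z\Bigr)\le C_\phi t^2 .
\]
\end{lemma}
\begin{proof}
Under this law, $\omega$ is a Poisson process of total intensity $\lambda p$, with one point for each message. Add a message $zv$ with $|v|\le1$, and evaluate at $z=t$. By Lemma \ref{lem:add}, the second derivatives in $z$ of $W$ and of $Wf_T\phi(x)$ are at most $C_\phi W$ in absolute value. Applying the involution to one input of the new message replaces $z$ by $-z$, so the first-order terms vanish after averaging in $X$. Thus the numerator and the denominator change by at most $C_\phi t^2Z$, and their ratio changes by at most $C_\phi t^2$. The Poisson Poincar\'e inequality \cite[Theorem 18.7]{LP} bounds the variance by $C_\phi\lambda pt^4$.
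\end{proof}

\section{A perturbation that the clause term does not see}\label{sec:null}

Let $\bar m$ satisfy \eqref{eq:sym}, and let $m^*=\cT\bar m$. The variables $(\omega,X)$ of $m^*$ are those of a cavity site built from $\bar m$, with the tilted law. Write $P_\omega$ for the conditional law of $X$ in $m^*$.

\subsection{The clause form}
Let $\nu_n$ be the shape law of the cascade with parameters $\zeta,\zeta_{k+1},\ldots,\zeta_{r-1}$, restricted to the event that all $n$ replicas pass through the same child of the root. We regard it as a measure on the shapes of leaves that descend from one vertex of depth $k+1$. Its total mass is $\prod_{i<n}(1-\zeta/i)$. In particular, $\nu_1$ has mass one and $\nu_3$ has mass at least $c$.

\begin{lemma}\label{lem:clause}
Let $v$ be an array on such a subtree, generated by kernels and bounded by $t$, and let $Q^v(T)$ be its multioverlaps. With the cascade weights of the subtree,
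\[
 \exp\Bigl(\zeta\,\E\log\sum_\alpha V_\alpha(1+v^\alpha)\Bigr)=1+\zeta\sum_{n\ge1}\frac{(-1)^{n-1}}n\int Q^v(T)\,\nu_n(dT).
\]
\end{lemma}
\begin{proof}
Denote the left side by $w$. In the cascade that defines $\nu_n$, let each child of the root independently carry a copy of $v$ with probability $\epsilon$, and the zero array otherwise. By \eqref{eq:RPC}, the expected logarithm of the resulting sum is $\zeta^{-1}\log(1+\epsilon(w-1))$. If we instead expand the logarithm in replicas, a shape that uses $l$ children of the root carries the factor $\epsilon^l$. Compare the coefficients of $\epsilon$.
\end{proof}

For bounded families $a^{(j)}=(a^{(j)}_T)$ indexed by shapes with an odd number of leaves, define
\begin{equation}\label{eq:C}
 \cC(a^{(1)},\ldots,a^{(p)})=\sum_{n\text{ odd}}\frac{t^n}n\int\prod_{j\le p}a_T^{(j)}\,\nu_n(dT).
\end{equation}
This symmetric multilinear form is the analogue of \eqref{eq:form}.

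\subsection{Choice of the perturbation}
\begin{proposition}\label{prop:null}
There is a function $g(\omega,X)$, odd in $X$ and bounded by $1/2$, such that the family $a_T(\omega)=\int f_T\,g\,dP_\omega$ has the following properties under the law of $\omega$ in $m^*$.
\begin{enumerate}
\item[(a)] Always $-Ct^{2/p}\le a_1\le0$, and $a_1\le-ct^{2/p}$ with probability at least $1/2$.
\item[(b)] For independent copies $\omega_1,\ldots,\omega_p$, we have $\E\,\cC(a(\omega_1),\ldots,a(\omega_p))^2\le Ct^{10}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cC_0$ be the sum of the terms $n=1$ and $n=3$ in \eqref{eq:C}. Since $\cC-\cC_0=O(t^5)$ on bounded families, it is enough to prove (b) for $\cC_0$. It also suffices to find $g$ bounded by a constant, since we can then rescale it. Below, $T$ denotes a shape of three leaves, and $\|\cdot\|_3$ is the norm of $L^2(\nu_3)$.

\emph{1. Two directions.}
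Let $\phi$ and $\psi$ be smooth, odd, nonzero functions, nonnegative on $[0,\infty)$. Let them be supported on $x_*\le|x|\le x_*+1$ and on $x_{**}\le|x|\le x_{**}+1$, respectively, where $x_{**}>x_*$ is a large constant. Put
\[
 A_T(\omega)=\int f_T\,\phi(x)\,dP_\omega,\qquad B_T(\omega)=\int f_T\,\psi(x)\,dP_\omega,
\]
and define $A_1,B_1$ in the same way. Let $\bar A,\bar B$ be the untilted expectations of $A\one\{D\le2\lambda p\}$ and $B\one\{D\le2\lambda p\}$. The event $D>2\lambda p$ has probability $O(t^2)$.

The untilted conditional variance of $x$ given $\omega$ has mean $pb^2q_{k+1}^{p-1}\ge c$ and variance at most $\lambda pt^4$. With probability at least $3/4$, it therefore lies between two positive constants. In that case $x$ is within $Ct$ of a Gaussian variable in Kolmogorov distance, by the Berry--Esseen theorem. Together with Lemma \ref{lem:tilt}, this shows that $\bar A_1$ and $\bar B_1$ are bounded below by positive constants. Rescale $\phi$ and $\psi$ so that $\bar A_1=\bar B_1=1$.

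The products $f_T\phi(x)$ and $f_T\psi(x)$ are even, so we may restrict attention to $x>0$. Lemma \ref{lem:tilt}(b) gives a constant $c_1>0$ with $\bar A_T\le1-2c_1$ for all $T$. It also gives $0\le1-\bar B_T\le Ce^{-2x_{**}}$, with $C$ independent of $x_{**}$. Fix $x_{**}$ so large that
\begin{equation}\label{eq:AB}
 \bar B_T-\bar A_T\ge c_1\qquad\text{for all }T .
\end{equation}

\emph{2. A zero of the averaged form.}
For $\tau\ge0$, let $\bar a=\bar B-(1+\tau)\bar A$. Then $\bar a_1=-\tau$, and by \eqref{eq:AB}, $c_1/2\le\bar a_T\le C$ as long as $\tau$ is less than a small constant. Because $p$ is odd,
\[
 \cC_0(\bar a,\ldots,\bar a)=-t\tau^p+\frac{t^3}3\int\bar a_T^p\,\nu_3(dT).
\]
By the intermediate value theorem, this vanishes for some $\tau$ with
\begin{equation}\label{eq:tau}
 ct^{2/p}\le\tau\le Ct^{2/p}.
\end{equation}
Fix this $\tau$ and consider the linear functional
\[
 \ell(a)=\frac{\cC_0(a,\bar a,\ldots,\bar a)}{t\tau^{p-1}}
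 =a_1+\frac{t^2}{3\tau^{p-1}}\int\bar a_T^{p-1}a_T\,\nu_3(dT).
\]
It satisfies
\begin{equation}\label{eq:ell}
 \ell(\bar a)=0,\qquad |\ell(a)-a_1|\le C\tau\|a\|_3 .
\end{equation}

\emph{3. Correction at each site.}
Let
\[
 \Delta(\omega)=|A_1-1|+|B_1-1|+\|A-\bar A\|_3+\|B-\bar B\|_3 .
\]
By Lemma \ref{lem:conc} and the density bound in Lemma \ref{lem:tilt}(a), under the law of $\omega$ in $m^*$,
\begin{equation}\label{eq:Delta}
 \E\bigl[\Delta^2\one\{D\le2\lambda p\}\bigr]\le Ct^2 .
\end{equation}
Call $\omega$ \emph{good} if $D\le2\lambda p$ and $\Delta\le c_2$, for a small constant $c_2$. This event has probability $1-O(t^2)$. On it $\ell(A(\omega))\ge1/2$, and we set
\[
 \gamma(\omega)=\frac{\ell(B(\omega))}{\ell(A(\omega))},\qquad g(\omega,X)=\psi(x)-\gamma(\omega)\phi(x).
\]
For other $\omega$, set $g=0$.

Let $\omega$ be good. Then $a(\omega)=B(\omega)-\gamma(\omega)A(\omega)$, and $\ell(a(\omega))=0$. Since $\ell(\bar B)/\ell(\bar A)=1+\tau$, we have $|\gamma(\omega)-1-\tau|\le C\Delta$. Hence $g$ is bounded, and $e=a(\omega)-\bar a$ satisfies $\|e\|_3\le C\Delta$. As $\ell(e)=0$, \eqref{eq:ell} gives the stronger bound
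\begin{equation}\label{eq:e1}
 |e_1|\le C\tau\Delta .
\end{equation}
For $c_2$ small enough, this is at most $\tau/2$, which proves (a).

\emph{4. The remaining error.}
If some $\omega_j$ is not good, the form vanishes. Otherwise, expand $\cC_0(\bar a+e^{(1)},\ldots,\bar a+e^{(p)})$ by multilinearity. The constant term and the linear terms are zero by construction. Every other term contains two factors $e^{(i)}$ and $e^{(j)}$ with $i\ne j$. By \eqref{eq:e1}, its part with $n=1$ is at most $Ct\tau^p\Delta(\omega_i)\Delta(\omega_j)$. By the Cauchy--Schwarz inequality, its part with $n=3$ is at most $Ct^3\Delta(\omega_i)\Delta(\omega_j)$. Thus, by \eqref{eq:tau},
\[
 |\cC_0|\le Ct^3\sum_{i<j}\Delta(\omega_i)\Delta(\omega_j).
\]
Independence and \eqref{eq:Delta} give $\E\,\cC_0^2\le Ct^{10}$.
\end{proof}

Define the trial $\widetilde m$ from $m^*$ as follows. Add an independent symmetric sign $s$ at the root, and replace the kernel $P_\omega(dX)$ by
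\begin{equation}\label{eq:perturbed}
 \bigl(1+s\,g(\omega,X)\bigr)P_\omega(dX).
\end{equation}
This is a probability kernel, since $g$ is odd and bounded by $1/2$. The cascade parameters, the other kernels and the value function are unchanged.

\section{Proof of the main theorem}\label{sec:end}

\subsection{The cost}
\begin{lemma}\label{lem:cost}
We have $\Psi(\widetilde m)\ge\Psi(m^*)-Ct^{10}$.
\end{lemma}
\begin{proof}
Apply the recursion \eqref{eq:rec} to $Y=\log(1+tJm_1\cdots m_p)$. By Lemma \ref{lem:clause}, for both trials,
\[
 e^{\zeta Y_{k+1}}=1+\zeta\sum_{n\ge1}\frac{(-1)^{n-1}(tJ)^n}n\int\prod_{j\le p}f_T(\omega_j,X_j)\,\nu_n(dT).
\]
Let $Z_{\rm cl}\ge1-t$ be the integral of this expression against $\prod_jP_{\omega_j}$. For even $n$, the integral of $f_T$ against \eqref{eq:perturbed} is the same as against $P_\omega$. For odd $n$, it changes from $0$ to $sa_T(\omega)$. The perturbation therefore adds
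\[
 Y'=\frac1\zeta\log\Bigl(1+\zeta Js_1\cdots s_p\,\frac{\cC(a(\omega_1),\ldots,a(\omega_p))}{Z_{\rm cl}}\Bigr)
\]
to $Y_k$. By Lemma \ref{lem:jensen}, $\Psi(\widetilde m)-\Psi(m^*)\ge\E\,\tE Y'$. The tilt does not depend on the signs $s_j$, and its density is bounded by \eqref{eq:abel}. Since $|\cC|\le2t$, the average of $Y'$ over $s_1$ is at least $-C\cC^2$. Now apply Proposition \ref{prop:null}(b).
\end{proof}

\subsection{The gain}
\begin{lemma}\label{lem:gain}
We have $\Phi(\widetilde m)\le\Phi(m^*)-ct^{8-8/p}$.
\end{lemma}
\begin{proof}
Consider a cavity site built from $m^*$, which is symmetric at depth $k+1$. We use the notation $D,W,Z,\E_X$ of Section \ref{sec:site} for this site, and write $(\omega_{a,j},X_{a,j})$ for the variables of its inputs. Put
\[
 g_a=J_a\prod_{j<p}g(\omega_{a,j},X_{a,j}),\qquad S_a=J_a\prod_{j<p}s_{a,j},\qquad \eta_a=\prod_{j<p}a_1(\omega_{a,j}).
\]
Given $D$, the $S_a$ are independent symmetric signs, independent of all the variables of the unperturbed site. Since $p-1$ is even, Proposition \ref{prop:null}(a) gives
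\begin{equation}\label{eq:eta}
 0\le\eta_a\le Ct^{2-2/p},\qquad \E\eta_a\ge ct^{2-2/p}.
\end{equation}

\emph{1. The gain is a relative entropy.}
The function $W$ is unchanged when the involution is applied to two inputs of the same message. Hence the perturbation replaces $Z$ by
\[
 \E_X\Bigl[W\prod_{a,j}\bigl(1+s_{a,j}g(\omega_{a,j},X_{a,j})\bigr)\Bigr]=\E_X\Bigl[W\prod_a(1+S_ag_a)\Bigr].
\]
Let $\E_D$ be the untilted expectation, given $D$, over the variables of the unperturbed site through depth $k+1$. Let $\rho=\rho_0\cdots\rho_{k-1}W/Z$ be the density of their tilted law, and define
\[
 \cD(S)=\E_D\Bigl[\rho\prod_a(1+S_ag_a)\Bigr].
\]
This is a probability density for the uniform measure on $S\in\{-1,+1\}^D$, whose expectation we denote by $\E_S$. Apply the upper bound of Lemma \ref{lem:jensen}, and then Jensen's inequality in the root variables other than $D$ and $S$. Using $\log\cD\le2(\sqrt\cD-1)$, we obtain
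\begin{equation}\label{eq:hell}
 \Phi(\widetilde m)-\Phi(m^*)\le\frac1\zeta\E\,\E_S\log\cD\le-\E\,\E_S(\sqrt\cD-1)^2 .
\end{equation}
In the rest of the proof, assume that $\lambda p/2\le D\le2\lambda p$. This event has probability at least $1/2$.

\emph{2. A test statistic.}
For each $S$, the product $\prod_a(1+S_ag_a)$ is a probability density under $\E_D$. By Jensen's inequality and Lemma \ref{lem:tilt}(a), $\E_S\cD^2\le\E_D\rho^2\le C$. The statistic $U=D^{-1}(\sum_aS_a)^2$ satisfies $\E_SU^4\le C$ and
\[
 \E_S[U(\cD-1)]=(D-1)\,\E_D[\rho g_1g_2].
\]
Write $\cD-1=(\sqrt\cD-1)(\sqrt\cD+1)$ and apply the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:test}
 \E_S(\sqrt\cD-1)^2\ge c\,\bigl((D-1)\,\E_D[\rho g_1g_2]\bigr)^2 .
\end{equation}

\emph{3. The correlation of two messages.}
Write $u_1=tv_1$ and $u_2=tv_2$. Apply Lemma \ref{lem:add} to the site with these two messages removed, and denote its function $W$ by $W^0$. Then
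\[
 W=\sum_{i,j\ge0}W_{ij}\,t^{i+j},\qquad |W_{ij}|\le2\cdot8^{i+j}\,W^0 .
\]
Applying the involution to one input of the first message reverses $g_1$ and multiplies $W_{ij}$ by $(-1)^i$, and similarly for the second message. Thus only odd $i$ and $j$ contribute to $\E_X[Wg_1g_2]$. Notice also that
\[
 \bar v_a=J_a\prod_{j<p}f_1(\omega_{a,j},X_{a,j}),\qquad \E_X[\bar v_ag_a]=\eta_a .
\]
We consider three kinds of terms.
\begin{itemize}
\item By \eqref{eq:derivs}, the term $i=j=1$ contributes at least $\zeta^2t^2\eta_1\eta_2\,\E_XW^0$.
\item By \eqref{eq:derivs} and Cauchy's estimate, $W_{1j}$ is $\bar v_1$ times a function that does not depend on the first message and is bounded by $C8^jW^0$. The terms with $i=1$ and $j\ge3$ therefore contribute $O(t^4\eta_1\E_XW^0)$. The terms with $j=1$ and $i\ge3$ are treated in the same way.
\item The terms with $i,j\ge3$ contribute $O(t^6\E_XW^0)$.
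\end{itemize}
By Lemma \ref{lem:tilt}(a), each of $\E_XW^0$, $Z$ and $\rho_0\cdots\rho_{k-1}$ lies between two positive constants. Under $\E_D$, the variables $\eta_1$ and $\eta_2$ are independent. Hence \eqref{eq:eta} gives
\[
 \E_D[\rho g_1g_2]\ge ct^{6-4/p}-Ct^{6-2/p}\ge\frac c2\,t^{6-4/p}
\]
for small $t$. Since $D-1\ge ct^{-2}$, the right side of \eqref{eq:test} is at least $ct^{8-8/p}$. Substituting this in \eqref{eq:hell} proves the lemma.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Choose $b'>b$ with $\inf\cG_{b'}=0$, and put $\theta=(b/b')^{2/(p-1)}<1$. Given $\mu$, let $\mu'$ be its image under $q\mapsto\theta q$. The pairs $(b,\mu)$ and $(b',\mu')$ define the same Gaussian field \eqref{eq:gauss}. Therefore
\[
 \cG_b(\mu)=\cG_{b'}(\mu')+(1-\theta)\frac{p-1}2\,b^2\int q^p\,d\mu\ge c\int q^p\,d\mu .
\]
By Lemma \ref{lem:gauss}, every trial satisfies $\cP(m)\ge\Fan$ when $t$ is small. Equality holds for $m=0$. The conclusion follows from \eqref{eq:lower} and $F_N\le\Fan$.

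(b) Since $t^2=b^2/\lambda$, we must show that $\liminf F_N-\inf\cP\ge ct^{8-8/p}$. If this difference exceeds $t^2$, there is nothing to prove. Otherwise, let $\bar m$ be given by Proposition \ref{prop:sym}, put $m^*=\cT\bar m$, and define $\widetilde m$ by \eqref{eq:perturbed}. By \eqref{eq:P}, Lemmas \ref{lem:cost} and \ref{lem:gain}, and \eqref{eq:sym},
\[
 \cP(\widetilde m)\le\cP(m^*)-ct^{8-8/p}+C\lambda t^{10}
 \le\liminf_{N\to\infty}F_N-ct^{8-8/p}+Ct^8 .
\]
For small $t$ the last term is less than half of the preceding one, and \eqref{eq:main} follows.
\end{proof}

\end{document}
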